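\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{df}{Definition}[section]
\newtheorem{lm}[df]{Lemma}
\newtheorem{Th}{Theorem}
\newtheorem{hyp}{Hypothesis}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\tc}{\tilde c}
\newcommand{\oO}{\overline{O}}
\renewcommand{\d}{{\rm d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Generic smoothness of subsolutions in discrete weak KAM theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bernard and Zavidovique proved that the $C^{1,1}$ subsolutions of a semiconcave cost on a closed manifold are dense among the continuous ones. We show that, for a cost of class $C^{2,\beta}$, one can replace $C^{1,1}$ by $C^\infty$ after adding a generic potential. Genericity holds in the $C^{2,\alpha}$ topology with $\alpha=\beta/50$, in every dimension and without a twist condition. In particular, Ma\~n\'e's conjecture for twist maps holds in a H\"older topology finer than $C^2$. We also treat merely semiconcave costs in the $C^2$ topology.
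\end{abstract}

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold with distance $\d$, and let $c:M\times M\to\R$ be a continuous cost. A subsolution of $c$ is a function $u:M\to\R$ such that
$$u(y)-u(x)\leq c(x,y)\qquad\text{for all }x,y\in M.$$
It is strict at $(x,y)$ if this inequality is strict there. A cycle of length $|X|=n$ is a sequence $X=(x_t)_{t\in\Z/n\Z}$ in $M$. We write $\overline X$ for the set of its steps $(x_t,x_{t+1})$, and we define its action and the critical value of $c$ by
$$S(X)=\sum_t c(x_t,x_{t+1}),\qquad a(c)=\inf_X\frac{S(X)}{|X|}.$$
A cycle is \emph{minimizing} if it attains this infimum. The cost $c-k$ has subsolutions exactly when $k\leq a(c)$, and then it has continuous ones, see \cite{Za3}. The subsolutions of $c-a(c)$ are called critical. The Aubry set $\overline{\mathcal A}$ consists of the pairs at which no critical subsolution is strict.

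\begin{hyp}\label{h1}\rm
The cost $c$ is semiconcave on $M\times M$, with a linear modulus.
\end{hyp}

Under this hypothesis, the main theorem of Bernard and Zavidovique \cite{BZ} states that $C^{1,1}$ subsolutions are uniformly dense among continuous subsolutions. Their existence had been proved in \cite{Za2}, after the results of \cite{FS,Be1} in continuous time. For an individual cost the regularity $C^{1,1}$ cannot be improved \cite{Be1,Za2}. Our purpose is to improve it to $C^\infty$ for most costs.

A \emph{potential} is a function $V\in C^\infty(M,\R)$. It defines the cost
$$c_V(x,y)=c(x,y)+\tfrac12\big(V(x)+V(y)\big).$$
This is equivalent to the usual perturbation $c(x,y)+V(x)$: cycles have the same action, and subsolutions differ by $V/2$.

\begin{df}\rm
The cost $c$ is \emph{regular} if there are a minimizing cycle $O$ with distinct points, a function $w\in C^\infty(M,\R)$ and a constant $\kappa>0$ such that
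$$c(x,y)-a(c)-w(y)+w(x)\geq\kappa\,\d\big((x,y),\oO\big)^2\qquad\text{for all }x,y\in M.$$
\end{df}

In that case $\overline{\mathcal A}=\oO$, and $w$ is a smooth critical subsolution which is strict outside the Aubry set.

\begin{hyp}\label{h2}\rm
The cost $c$ is semiconcave and, for some $\beta\in(0,1]$, it is of class $C^{2,\beta}$ near each point where it is differentiable.
\end{hyp}

This holds for every $c\in C^{2,\beta}(M\times M)$. Our main result is:

\begin{Th}\label{main}
Assume Hypothesis \ref{h2} and set $\alpha=\beta/50$. The potentials $V$ for which $c_V$ is regular form a subset of $C^\infty(M,\R)$ which is open for the $C^2$ norm and dense for the $C^{2,\alpha}$ norm. For each such $V$ and each $k\leq a(c_V)$, the $C^\infty$ subsolutions of $c_V-k$ are uniformly dense among its continuous subsolutions.
\end{Th}

This statement is tied to Ma\~n\'e's conjecture that the Aubry set is generically a hyperbolic periodic orbit. In continuous time, such an Aubry set yields smooth critical subsolutions \cite{Be2}. Conversely, Figalli and Rifford \cite{FR} used smooth subsolutions to close Aubry sets. In the $C^2$ topology, the conjecture was treated on surfaces by Contreras \cite{Co2}. It was recently proved in all dimensions by Du, Su and Thieullen \cite{DST2}, for Tonelli Lagrangians and for twist maps of $\mathbb T^d\times\R^d$. Their paper \cite{DST1} on the cylinder also gives $C^\infty$--small closing perturbations when $d=1$ and the Aubry set is hyperbolic and minimal. We know of no earlier unconditional result in a topology finer than $C^2$.

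Theorem \ref{main} gives one for twist maps. If $\mathcal S$ is a generating function as in \cite{DST2}, the cost $c(x,y)=\min_{k\in\Z^d}\mathcal S(x,y+k)$ is locally a minimum of finitely many branches, whose differentials are distinct by the twist condition. It therefore satisfies Hypothesis \ref{h2} when $\mathcal S$ is locally $C^{2,\beta}$. For a regular cost the second variation along $O$ is uniformly positive. This excludes nonzero bounded Jacobi fields, so the orbit is hyperbolic. Thus Ma\~n\'e's conjecture holds for smooth twist maps in the $C^{2,1/50}$ topology, in every dimension.

Under Hypothesis \ref{h1} alone, we have a result in the $C^2$ topology. Here and below, twice differentiable at a point means having a second order Taylor expansion there.

\begin{Th}\label{semi}
Assume Hypothesis \ref{h1}. For a $C^2$--dense set of potentials $V$, the cost $c_V$ is regular or has a minimizing cycle of length one. If $c$ is twice differentiable at every point of the diagonal, then $c_V$ is regular for a $C^2$--dense set of potentials, and for these the last assertion of Theorem \ref{main} holds.
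\end{Th}

The condition on the diagonal cannot be dropped. The Appendix gives a $C^{1,1}$ cost $c$ such that $c_V$ has no $C^2$ critical subsolution for any $C^2$--small $V$.

We do not reach density in the $C^\infty$ topology, which remains open, and the exponent $\beta/50$ is not optimized. Unlike \cite{BZ}, we only consider compact manifolds.

The proof of Theorem \ref{main} runs as follows. If no small potential creates a minimizing cycle, then the shortest cycles which are minimizing up to an error $s$ have length between a large power of $\log(1/s)$ and a small power of $1/s$. Two auxiliary potentials force nearby arcs of such a cycle to separate quickly, and prevent them from meeting again soon. An entropy count shows that the cycle is too short for this.

Several ingredients come from earlier work. The selection of cycles of least supercritical action, and the gain of a small factor by averaging, appear in \cite{DST2}. Lemma \ref{average} is a variant in which the gain is the length of the cycle. Penalizing the distance to a well separated cycle, and cutting a cycle at a close return, are methods from ergodic optimization \cite{Co1,HLMXZ}. The ordering argument in Lemma \ref{chains} is adapted from Bressaud and Quas \cite{BQ}.

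\section{Preliminaries}

Given a critical subsolution $u$, we set
$$\tc(x,y)=c(x,y)-a(c)-u(y)+u(x)\geq0.$$
The \emph{excess} $E(X)$ of a cycle, or of a chain $X=(x_0,\dots,x_n)$, is the sum of $\tc$ over its steps. For a cycle it equals $S(X)-a(c)|X|$. A cycle is \emph{optimal} if it has the least action among cycles of the same length. We denote by $\langle f\rangle_X$ the mean of a function $f$ along a cycle $X$. We work in exponential charts and write $x+\xi$ for $\exp_x\xi$.

\begin{lm}\label{move}
Assume Hypothesis \ref{h1}. There is $K\geq1$, depending only on $M$ and on a semiconcavity constant of $c$, such that
$$E(Y)\leq 2E(X)+K\sum_t\d(x_t,y_t)^2$$
whenever $X$ and $Y$ are cycles of the same length, or chains with the same length and endpoints. The factor $2$ can be omitted if $X$ is an optimal cycle. Moreover, there exist cycles of arbitrarily small excess.
\end{lm}

\begin{proof}
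Summing the semiconcavity inequalities of the steps, we find a covector $p$ such that
$$0\leq E(X+\xi)\leq E(X)+p\cdot\xi+K_0|\xi|^2,\qquad |\xi|^2=\sum_t|\xi_t|^2,$$
for all variations $\xi$ of the free points. Taking $\xi=-p/(2K_0)$ gives $|p|^2\leq4K_0E(X)$, hence $p\cdot\xi\leq E(X)+K_0|\xi|^2$ for all $\xi$. If $X$ is optimal, then $p=0$.

For the last claim, cover $M$ by $J$ balls of radius $r$ and take a cycle with $E(X)\leq r^2|X|/J$. One ball is visited $k\geq|X|/J$ times. Moving these visits to its center produces a concatenation of $k$ cycles, of total excess at most $(2+K)kr^2$. One of them has excess at most $(2+K)r^2$.
\end{proof}

In particular, if $O=(x_t)$ is a cycle of length at least two, then for all $x\in M$
\begin{equation}\label{jump}
\tc(x_{t-1},x)+\tc(x,x_{t+1})\leq2E(O)+K\d(x,x_t)^2.
\end{equation}

\begin{lm}\label{quad}
Let $(Q_t)_{t\in\Z}$ be an $n$--periodic sequence of quadratic forms such that $\sum_tQ_t(\xi_t,\xi_{t+1})\geq0$ for every finitely supported sequence of vectors $(\xi_t)$. There is an $n$--periodic sequence of quadratic forms $P_t$ such that
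$$P_{t+1}(\zeta)-P_t(\xi)\leq Q_t(\xi,\zeta).$$
In particular $-Q_t(\xi,0)\leq P_t(\xi)\leq Q_{t-1}(0,\xi)$.
\end{lm}

\begin{proof}
Let $P_t(\xi)$ be the infimum of $\sum_{s<t}Q_s(\xi_s,\xi_{s+1})$ over finitely supported sequences with $\xi_t=\xi$. It is at least $-Q_t(\xi,0)$. If the support is restricted to $[t-k,t]$, the infimum is a finite partial minimum of a quadratic form, hence a quadratic form. So is its limit $P_t$ as $k\to\infty$. Periodicity and the inequality follow from the definition.
\end{proof}

We will use two elementary constructions.
\begin{itemize}
\item \emph{Penalization.} Fix a smooth function $\varphi$ on $[0,\infty)$ with $\varphi(s)=s$ near $0$, $\varphi(s)\geq\min(s,1)$, and $\varphi=1$ on $[1,\infty)$. If the points of a cycle $O$ are at mutual distance at least $2r$, and $r$ is less than a constant depending on $M$, we set
$$D_{O,r}(x)=r^2\varphi\big(\d(x,O)^2/r^2\big)\geq\min\big(\d(x,O),r\big)^2.$$
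This function is smooth, with $\|D_{O,r}\|_{C^2}\leq C$ and $\|D_{O,r}\|_{C^{2,\alpha}}\leq Cr^{-\alpha}$, where $C$ depends only on $M$.
\item \emph{Gluing.} For $\delta>0$ let $T_\delta(s)={\rm sign}(s)\max(|s|-\delta,0)$, and set $[u,w]_\delta=w+T_\delta(u-w)$. This function is within $\delta$ of $u$, and equals $w$ where $|u-w|\leq\delta$. Since $T_\delta$ is nondecreasing and $1$--Lipschitz, its increment between two points is a convex combination of those of $u$ and $w$.
\end{itemize}

\section{Regular costs}

This section is a discrete counterpart of \cite{Be2}, in which no dynamics is assumed.

\begin{lm}\label{glue}
Let $O$ be a minimizing cycle and $u$ a continuous critical subsolution which is strict outside $\oO$. Let $w$ be a smooth function which satisfies the critical subsolution inequality on an open neighborhood $N$ of $\oO$, strictly outside $\oO$. Then $u$ is a uniform limit of smooth critical subsolutions which are strict outside $\oO$ and differ from $w$ by a constant near $O$.
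\end{lm}

\begin{proof}
Since $O$ is minimizing, the inequalities for $u$ and $w$ are equalities on $\oO$. We can therefore assume that $u=w$ on $O$. Outside $N$ the function $\tc$ has a positive lower bound. Hence, for small $\delta$, the function $v=[u,w]_\delta$ is a critical subsolution, strict outside $\oO$. It equals $w$ near the closure of some open neighborhood $U$ of $O$. So $v$ is a uniform limit of smooth functions equal to $v$ on $U$. These are eventually subsolutions, strict outside $\oO$, because $v$ is uniformly strict outside $U\times U$.
\end{proof}

\begin{lm}\label{dense}
If $c$ is regular and $k\leq a(c)$, the smooth subsolutions of $c-k$ are uniformly dense among the continuous ones.
\end{lm}

\begin{proof}
A continuous subsolution $u$ is the limit of $u_t=(1-t)u+tw$ as $t\downarrow0$. If $k<a(c)$, then $u_t$ is strict everywhere, and every function uniformly close to it is a subsolution. If $k=a(c)$, we apply Lemma \ref{glue} to $u_t$.
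\end{proof}

\begin{lm}\label{reg}
Let $O$ be a minimizing cycle of least length, and assume that $c$ is twice differentiable at each step of $O$. Then $c_V$ is regular for $V=\tau D_{O,r}$, with $r$ small and any $\tau>0$.
\end{lm}

\begin{proof}
The points $x_t$ of $O$ are distinct, since otherwise $O$ would split into shorter minimizing cycles. Let $u$ be a continuous critical subsolution of $c$. It is strict at $(x_i,x_j)$ when $j\neq i+1$, since otherwise $(x_j,\dots,x_i)$ would be a shorter minimizing cycle. So $u$ is a critical subsolution of $c_V$ which is strict outside $\oO$.

All multiples of $O$ are optimal. The Taylor expansions therefore have the form
\begin{equation}\label{taylor}
c(x_t+\xi,x_{t+1}+\zeta)=c(x_t,x_{t+1})-p_t\cdot\xi+p_{t+1}\cdot\zeta+Q_t(\xi,\zeta)+o(|\xi|^2+|\zeta|^2),
\end{equation}
and Lemma \ref{quad} applies to the forms $Q_t$. Let $w$ be smooth, with $w(x_t+\xi)=u(x_t)+p_t\cdot\xi+P_t(\xi)$ for small $\xi$. Near $\oO$ we have
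$$c_V(x,y)-a(c)-w(y)+w(x)\geq\tfrac\tau4\,\d\big((x,y),\oO\big)^2.$$
We conclude by Lemma \ref{glue} and compactness.
\end{proof}

\begin{lm}\label{open}
If $c$ is regular and of class $C^2$ near $\oO$, then $c_V$ is regular for every $C^2$--small potential $V$.
\end{lm}

\begin{proof}
The function $c(x,y)-a(c)-w(y)+w(x)$ has a positive definite Hessian on $\oO$, so $O$ is a nondegenerate minimum of the action. The action of $c_V$ thus has a critical point $O'$ close to $O$. Let $b$ be its mean action. By prescribing the $1$--jet of a $C^2$--small smooth function $f$ on $O'$, we can arrange that
$$c_V(x,y)-b-(w+f)(y)+(w+f)(x)$$
vanishes, together with its differential, on $\overline{O'}$. This function is uniformly convex in fixed charts around the points of $\oO$, and positive elsewhere. Hence $b=a(c_V)$ and $c_V$ is regular.
\end{proof}

\section{The semiconcave case}

In this section we assume Hypothesis \ref{h1} and prove Theorem \ref{semi}. We take $K$ in Lemma \ref{move} to be valid for all the costs $c_V$ with $\|V\|_{C^2}\leq1$.

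\begin{lm}\label{average}
Assume that every cycle has action at least $m>0$, and let $O$ be a cycle of action $m$ and length $n$. The points of $O$ are at mutual distance at least $\sqrt{m/K}$. If $n\geq n_0$, then $O$ is minimizing for $c_V$, where $V\geq0$ is a potential which vanishes on $O$ and satisfies
$$\|V\|_{C^2}\leq\frac Cn,\qquad\|V\|_{C^{2,\alpha}}\leq\frac{C}{n\,m^{\alpha/2}}\quad(0<\alpha\leq1).$$
The constants $n_0$ and $C$ depend only on $M$ and $K$.
\end{lm}

\begin{proof}
Replacing $x_j$ by $x_i$ splits $O$ into two cycles, so $2m\leq m+K\d(x_i,x_j)^2$. In particular $m$ is bounded if $n\geq2$. Hence $D=D_{O,r}$ is defined for $r=\kappa\sqrt m$, with a small constant $\kappa$. We set $V=BD/n$, where $B=1+K+\kappa^{-2}$. We choose $n_0$ so that $V\leq D$ and $\|V\|_{C^2}\leq1$.

Let $Z=(z_t)$ be an optimal cycle for $c_V$. For $p\in O$, let $I_p$ be the set of times $t$ such that $\d(z_t,p)<r$. These sets are disjoint. Let $Z^p$ be the cycle obtained by replacing $z_t$ by $p$ for all $t\in I_p$. It passes $|I_p|$ times through $p$, so its action for $c$ is at least $m|I_p|$. Lemma \ref{move}, applied to $c_V$, gives
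$$m|I_p|\leq S(Z^p)\leq S(Z)+\sum_{t\in I_p}\big(V(z_t)+K\d(z_t,p)^2\big)\leq S(Z)+(1+K)\sum_{t\in I_p}D(z_t),$$
where $S$ is the action for $c$. If $t$ belongs to no $I_p$, then $m=\kappa^{-2}D(z_t)$. Summing over $p$ and over these remaining times, we obtain
$$m|Z|\leq nS(Z)+B\sum_tD(z_t)=n\Big(S(Z)+\sum_tV(z_t)\Big).$$
So the mean action of $Z$ for $c_V$ is at least $m/n$, which is that of $O$.
\end{proof}

We will apply this to the costs $c-a(c)+\lambda$, $\lambda>0$, whose least action is
\begin{equation}\label{m}
m(\lambda)=\min_X\big(E(X)+\lambda|X|\big).
\end{equation}
This function is concave and satisfies $m(\lambda)\geq\lambda$. By Lemma \ref{move} it tends to $0$ with $\lambda$. So it takes every positive value.

The next statement is a form of Jensen's lemma, see \cite[Lemma A.3]{CIL}.

\begin{lm}\label{jensen}
Let $n\geq2$, and assume that every optimal cycle of length $n$ has distinct points. There are arbitrarily $C^2$--small potentials $W$ such that $c_W$ is twice differentiable at each step of one of its optimal cycles of length $n$.
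\end{lm}

\begin{proof}
Let $O$ be an optimal cycle of length $n$. After adding a small multiple of $D_{O,r}$, all such cycles are orderings of the points of $O$. Let $B$ be a product of small disjoint coordinate balls centered at these points. For $x=(x_1,\dots,x_n)\in B$, let $F(x)$ be the least action of an ordering of the $x_i$. The function $F$ is semiconcave.

Choose potentials $W_q$, depending linearly on $q=(q_1,\dots,q_n)$, and equal to $q_i\cdot x_i$ on the $i$--th ball. For small $q$, an optimal cycle of $c_{W_q}$ is an ordering of a point $x(q)$ which is close to the center of $B$ and minimizes $F(x)+q\cdot x$. For $x=x(q)$, $x'=x(q')$ and $y\in B$, we have
$$F(x)-q\cdot(x'-x)-q'\cdot(y-x')\leq F(y)\leq F(x)-q\cdot(y-x)+C|y-x|^2.$$
Thus $(q-q')\cdot(y-x')\leq C|y-x|^2$, and taking $y-x'$ in the direction of $q-q'$ gives $|q-q'|\leq4C|x-x'|$. The points $x(q)$ therefore form a set of positive outer measure. By Alexandrov's theorem, $c$ is twice differentiable almost everywhere. So for almost every $x\in B$, hence for some $x(q)$, it is twice differentiable at all the pairs $(x_i,x_j)$ with $i\neq j$.
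\end{proof}

\begin{proof}[Proof of Theorem \ref{semi}]
Let $\mathcal U$ be an open $C^2$--ball of potentials. Let $\nu(V)$ be the least length of a minimizing cycle of $c_V$, with $\nu(V)=\infty$ if there is none.

Assume first that $\nu$ is bounded on $\mathcal U$, and let $V$ realize its maximum $n$. If $n=1$, the first assertion holds for $V$, and the second follows from Lemma \ref{reg}. Let $n\geq2$. The condition $\nu\geq n$ is open, so $\nu=n$ near $V$. For potentials near $V$, the optimal cycles of length $n$ are thus minimizing cycles of least length, and have distinct points. Lemmas \ref{jensen} and \ref{reg} provide a regular cost.

Assume now that $\nu$ is unbounded on $\mathcal U$. Given a large $n_1$, replace $c$ by $c_V$, where $V\in\mathcal U$ and $\nu(V)\geq n_1$. For small $\lambda$, the cycles realizing (\ref{m}) have length at least $n_1$. Choose such a $\lambda$ at which $m$ is differentiable. These cycles then all have the same length $n=m'(\lambda)$. Only finitely many lengths compete, so the cycles of least action still have length $n$ after a small potential is added to $c-a(c)+\lambda$. By Lemma \ref{jensen} we can therefore assume that the cost is twice differentiable at each step of one of them, $O$. Lemma \ref{average} makes $O$ minimizing by a potential of $C^2$ norm at most $C/n_1$. Shorter cycles are not minimizing, since their action is at least that of $O$. Lemma \ref{reg} then provides a regular cost, with a potential arbitrarily close to $\mathcal U$.

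The density of smooth subsolutions is given by Lemma \ref{dense}.
\end{proof}

\section{Two auxiliary potentials}

From now on we assume Hypothesis \ref{h2}, and we set
$$\alpha=\beta/50,\qquad\theta=\beta/20.$$
Consider a step of an optimal cycle of $c_V$ of length at least two. The other terms of the action are semiconcave in the two points of this step. So $c$ has a lower support paraboloid there, with constants that are uniform for $\|V\|_{C^2}\leq1$. This property passes to limits, and it implies differentiability. By compactness, $c$ is uniformly $C^{2,\beta}$ within a fixed distance of all these steps. All Taylor expansions below are taken there.

The same argument shows that $c$ is $C^2$ near the steps of any minimizing cycle of any $c_V$, since we may run through the cycle twice. Moreover, $c_V$ satisfies Hypothesis \ref{h2}. In view of Lemmas \ref{dense}, \ref{reg} and \ref{open}, Theorem \ref{main} will be proved once we have derived a contradiction from the following assumption, where $0<\e<1$:
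\begin{equation}\label{absurd}
\text{no cost $c_V$ with $\|V\|_{C^{2,\alpha}}<\e$ has a minimizing cycle.}
\end{equation}
We assume (\ref{absurd}) in this section and the next. Constants $C$ may depend on $M$, $c$, $\beta$ and $\e$, but not on the parameters $s$ and $L$ below.

\begin{lm}\label{short}
Let $\|V\|_{C^{2,\alpha}}\leq\e/2$ and $0<s\leq1$. The cost $c_V$ has an optimal cycle of excess at most $s$ and length at most $Cs^{-\alpha/2}$, whose points are at mutual distance at least $\sqrt s/C$.
\end{lm}

\begin{proof}
Take a cycle realizing (\ref{m}) for $c_V$, with $m(\lambda)=s$. By Lemma \ref{average} its points are separated as stated, and a greater length would contradict (\ref{absurd}).
\end{proof}

Let $L$ be a large parameter, and set
$$\varrho=L^{-8/\beta},\qquad h=\varrho^{2+\theta}.$$
The first potential is convex where almost minimizing cycles spend most of their time.

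\begin{lm}\label{convex}
There is a potential $V_1\geq0$ such that
\begin{itemize}
\item $\|V_1\|_{C^k}\leq Ch\varrho^{-k}$ for $0\leq k\leq3$,
\item $a(c_{V_1})\leq a(c)+CL^{-3.2}h$,
\item the Hessian of $V_1$ is at least $L^{-4}$ wherever $V_1<h$.
\end{itemize}
\end{lm}

\begin{proof}
Lemma \ref{short} gives a cycle $X$ for $c$, of excess at most $L^{-4}\varrho^2$, whose length $n$ satisfies $n^2\leq CL^{20\alpha/\beta}=CL^{0.4}$. Since $\varrho^{-\theta}=L^{0.4}$, we have
\begin{equation}\label{small}
L^{-4}n^2\varrho^2\leq CL^{-3.2}h.
\end{equation}
Start with the closed balls of radius $2\varrho$ around the points of $X$. Whenever two balls $B(z,R)$ and $B(z',R')$ meet, replace them by a ball of radius $R+R'$ whose center is within $R'$ of $z$ and within $R$ of $z'$. We end with disjoint balls $B(z_i,R_i+\varrho)$ such that $\varrho\leq R_i\leq2n\varrho$ and the balls $B(z_i,R_i)$ cover $X$. Their radii tend to $0$ as $L\to\infty$. So on the $i$--th ball, $d_i=\d(\cdot,z_i)$ is convex and the Hessian of $d_i^2$ is at least $1$.

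Fix a smooth nondecreasing function $f$ on $\R$, convex on $(-\infty,1/2]$, with $f=0$ on $(-\infty,0]$, $f(1/2)=1$ and $f=2$ on $[1,\infty)$. Fix a smooth $\chi\geq0$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. We set
$$V_1=h\,f\Big(\frac{d_i-R_i}{\varrho}\Big)+L^{-4}d_i^2\,\chi\Big(\frac{d_i-R_i}{\varrho}\Big)$$
on the $i$--th ball, and $V_1=2h$ elsewhere. The first claim follows from (\ref{small}). So does the second, by evaluating the mean action of $X$. If $V_1<h$ at some point, then $d_i<R_i+\varrho/2$ there for some $i$, and the third claim follows.
\end{proof}

The second potential forces all almost minimizing cycles to visit small balls with almost the same frequency. It comes from the classical fact that a farthest point of a compact set in a Euclidean space is strongly exposed.

\begin{lm}\label{rigid}
There is a potential $V_2$ with
$$\|V_2\|_{C^0}\leq CL^{-10/\theta},\qquad\|V_2\|_{C^2}\leq CL^{-5},\qquad\|V_2\|_{C^{2,\theta}}\leq C,$$
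such that the excess $E$ of the cost $c'=c_{V_1+V_2}$ has the following property. For each $x\in M$ and each $r\in[e^{-4L},L^{-5/\theta}]$, there is a function $\psi\geq0$, equal to $1$ at $x$ and vanishing outside $B(x,r)$, such that for all cycles $X$ and $Y$
\begin{equation}\label{stat}
r^{2+\theta}\big(\langle\psi\rangle_X-\langle\psi\rangle_Y\big)^2\leq C\Big(\frac{E(X)}{|X|}+\frac{E(Y)}{|Y|}\Big).
\end{equation}
\end{lm}

\begin{proof}
For each dyadic $\rho\in[e^{-5L},L^{-5/\theta}]$, choose a maximal $\rho$--separated subset of $M$. To each of its points attach a smooth function with values in $[0,1]$, equal to $1$ within distance $\rho$, vanishing beyond distance $2\rho$, and with $C^k$ norms $O(\rho^{-k})$. Give it the weight $\rho^{2+\theta}$. We obtain a finite family of functions $\psi_i$ with weights $\sigma_i$.

To each cycle $X$ associate the point $(b,z)$, where $b$ is its mean action for $c_{V_1}$ and $z_i=\langle\psi_i\rangle_X$. Let $(b^*,z^*)$ minimize $b-\sum\sigma_iz_i^2$ on the closure of the set of these points. On this closure we have
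$$b-2\sum_i\sigma_iz_i^*z_i\geq b^*-2\sum_i\sigma_i(z_i^*)^2+\sum_i\sigma_i(z_i-z_i^*)^2.$$
Set $V_2=-2\sum\sigma_iz_i^*\psi_i$. The left side is the mean action for $c'$, and equality holds at $(b^*,z^*)$. Hence
$$E(X)/|X|\geq\sigma_i\big(\langle\psi_i\rangle_X-z_i^*\big)^2$$
for every $X$ and $i$. This gives (\ref{stat}), with a function $\psi_i$ of scale $\rho\in(r/8,r/4]$.

At each scale the supports have bounded overlap, and $0\leq z_i^*\leq1$. So the part of $V_2$ of scale $\rho$ has $C^k$ norm $O(\rho^{2+\theta-k})$ for $k\leq3$. The bounds on $V_2$ follow by dyadic summation.
\end{proof}

The potential $V_1+V_2$ is bounded in $C^{2,\theta}$ and tends to $0$ in $C^{2,\alpha}$ as $L\to\infty$. Thus Lemma \ref{short} applies to $c'$, and $c'$ is uniformly $C^{2,\theta}$ near the steps of its optimal cycles of length at least two.

\section{Proof of Theorem \ref{main}}

Throughout this section $L$ is large. Unless otherwise stated, the action, the excess $E$ and the function $\tc$ refer to the cost $c'$ and to one of its critical subsolutions $u$. Let $g(s)$ be the least length of a cycle of excess at most $s$.

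\begin{lm}\label{double}
If $e^{-7L}\leq s\leq L^{-10/\theta}$, then $g(s^{1.1})\geq2g(s)$.
\end{lm}

\begin{proof}
Assume that $n=g(s^{1.1})<2g(s)$. Let $O=(x_t)$ be an optimal cycle of length $n$. Its excess $E=E(O)$ is at most $s^{1.1}$, and its mean action is $b=a(c')+E/n$. By Lemma \ref{short}, $n\leq Cs^{-0.55\alpha}$. Also $n\geq2$, because $c'$ is uniformly close to $c$, which has no minimizing cycle of length one.

Replacing $x_j$ by $x_i$ splits $O$ into two cycles. One has length less than $g(s)$, so $s<E+K\d(x_i,x_j)^2$. The balls $B_t=B(x_t,r)$ with $r=\sqrt{s/(8K)}$ are therefore disjoint. Set
$$D=D_{O,r},\qquad\tau=s^\alpha,\qquad c''=c'_{\tau D}-b.$$
We will construct a subsolution of $c''$. Then $O$ is minimizing for $c'_{\tau D}$. This contradicts (\ref{absurd}), since $\|\tau D\|_{C^{2,\alpha}}\leq Cs^{\alpha/2}$.

\smallskip
\emph{A local subsolution.} Let $H$ be the Hessian of the action at the cycle $O$ run $k$ times. If $\zeta$ is a variation with $|\zeta_t|\leq1$ for all $t$, the two cycles $(x_t\pm r\zeta_t)$ have nonnegative excess. Hence
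$$0\leq2kE+r^2\langle H\zeta,\zeta\rangle+Cr^{2+\theta}|\zeta|^2.$$
The operator $H$ commutes with the shift by $n$. So its least eigenvalue $\lambda$ has a complex eigenvector $\xi$ such that $|\xi_t|$ is $n$--periodic. We normalize it by $|\xi_1|^2+\dots+|\xi_n|^2=1$. Adding the inequalities for its real and imaginary parts gives
$$\lambda\geq-4E/r^2-Cr^\theta\geq-C(s^{0.1}+s^{\theta/2})\geq-\tau,$$
since $\alpha<\theta/2<0.1$.

Expand $c'$ along $O$ as in (\ref{taylor}). Since $k$ is arbitrary, Lemma \ref{quad} applies to the forms $Q_t(\xi,\zeta)+\frac\tau4(|\xi|^2+|\zeta|^2)$. It gives uniformly bounded forms $P_t$. Define $w$ on $B_t$ by
$$w(x_t+\xi)=w_t+p_t\cdot\xi+P_t(\xi),\qquad w_0=u(x_0),\quad w_{t+1}-w_t=c'(x_t,x_{t+1})-b.$$
On $B_t\times B_{t+1}$ the Taylor remainder is at most $Cr^\theta(|\xi|^2+|\zeta|^2)$, and $Cr^\theta\leq\tau/4$. So $w$ satisfies the subsolution inequality for $c''$ on $N=\bigcup_tB_t\times B_{t+1}$.

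We have $|w_t-u(x_t)|\leq E$. Writing $u(x)=u(x_{t-1})+c'(x_{t-1},x)-a(c')-\tc(x_{t-1},x)$ and using (\ref{jump}), we deduce that
\begin{equation}\label{close}
|u-w|\leq C(E+D)\qquad\text{on each }B_t.
\end{equation}

\smallskip
\emph{The pairs outside $N$.} We claim that
\begin{equation}\label{slack}
\tc(x,y)+D(x)+D(y)\geq s^{1.05}\qquad\text{for }(x,y)\notin N.
\end{equation}
This is clear if $x$ or $y$ lies in no ball, since $D=r^2$ there. Let $x\in B_i$ and $y\in B_j$, with $j\neq i+1$. The cycle $(x_j,\dots,x_i)$ misses $B_{i+1}$. Comparing it with $O$ by (\ref{stat}) gives
$$\tc(x_i,x_j)+2E\geq\frac{r^{2+\theta}}{Cn^2}\geq\frac{s^{1.047}}{C}.$$
Now apply Lemma \ref{move} to the chains $(x_{i-1},x,y,x_{j+1})$ and $(x_{i-1},x_i,x_j,x_{j+1})$. Together with (\ref{jump}), it gives
$$\tc(x_i,x_j)\leq C\big(\tc(x,y)+E+D(x)+D(y)\big).$$
Since $E\leq s^{1.1}$, the claim follows.

\smallskip
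\emph{Gluing.} By (\ref{close}), there is $\delta\leq CE/\tau\leq Cs^{1.08}$ such that $|u-w|\leq\delta$ at all points of the balls where $\tau D\leq2E$. Let $v=[u,w]_\delta$ on the balls and $v=u$ elsewhere. We check that $v$ is a subsolution of $c''$, using the identity
$$c''(x,y)-u(y)+u(x)=\tc(x,y)+\tfrac\tau2\big(D(x)+D(y)\big)-E/n.$$
Outside $N$, this quantity is at least $s^{1.07}/2-E\geq2\delta$ by (\ref{slack}), and $|v-u|\leq\delta$. Let $(x,y)\in N$. If $\tau(D(x)+D(y))\leq2E$, then $v=w$ at $x$ and $y$. Otherwise both $u$ and $w$ satisfy the subsolution inequality at $(x,y)$, and so does $v$.
\end{proof}

Iterating Lemma \ref{double}, and using $\log2/\log1.1>7.2$ and $5\cdot1.1^3<7$, we get
\begin{equation}\label{long}
g(e^{-L})\geq L^7,\qquad g(e^{-7L})\geq8\,g(e^{-5L}).
\end{equation}

We now fix the cycle $O=(x_i)_{i\in\Z/n\Z}$ given by Lemma \ref{short} for $c'$ and $s=e^{-7L}$. It is optimal and satisfies
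\begin{equation}\label{O}
E(O)\leq e^{-7L},\qquad8\,g(e^{-5L})\leq n\leq e^{L/10},\qquad\d(x_i,x_{i'})\geq e^{-4L}\quad(i\neq i').
\end{equation}
We partition its indices in two ways, at the scales $\delta=e^{-2L}$ and $\rho=e^{-L}$.

Let $O'$ be a cycle of length $g(e^{-5L})$ and excess at most $e^{-5L}$. Each $x_i$ is within $\delta$ of $O'$. Indeed, otherwise (\ref{stat}) would give $\delta^{2+\theta}n^{-2}\leq Ce^{-5L}$, whereas the left side is at least $e^{-4.3L}$. We can thus divide $\Z/n\Z$ into at most $n/8$ \emph{cells}, such that $\d(x_i,x_{i'})\leq2\delta$ when $i$ and $i'$ are in the same cell. We write $\Gamma(i)$ for the cell of $i$.

Next, join $i$ and $i'$ by an edge when $\d(x_i,x_{i'})\leq\rho$. The \emph{label} $\ell(i)$ is the connected component of $i$ in this graph. Two points with the same label are within $n\rho\leq e^{-0.9L}$ of each other. Set $J=\lceil L^{3.1}\rceil$ and
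$$W^\pm(i)=\big(\ell(i),\ell(i\pm1),\dots,\ell(i\pm J)\big),\qquad W(i)=\big(W^-(i),W^+(i)\big).$$

\begin{lm}\label{separate}
For at least $3n/4$ indices $i$, there is no $i'\neq i$ such that $W(i')=W(i)$.
\end{lm}

\begin{proof}
Let $\tc_0\geq0$ be the analogue of $\tc$ for the unperturbed cost $c$. The mean of $\tc_0(x_t,x_{t+1})+V_1(x_t)$ along $O$ equals
$$a(c')-a(c)+E(O)/n-\langle V_2\rangle_O.$$
By Lemmas \ref{convex} and \ref{rigid}, this is at most $CL^{-3.2}h$. Since $JL^{-3.2}\to0$, Markov's inequality shows that at least $3n/4$ indices $i$ satisfy
$$\sum_{|t-i|\leq J}\big(\tc_0(x_t,x_{t+1})+V_1(x_t)\big)<h.$$
Consider such an index, say $i=0$, and the chain $X=(x_{-J},\dots,x_J)$.

Let $\zeta$ be a variation of $X$ which vanishes at the endpoints, with $|\zeta|=1$. The two chains $X\pm h^{1/3}\zeta$ have nonnegative excess for $c$. So the Hessian $H_0$ at $X$ of the action for $c$ satisfies
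$$\langle H_0\zeta,\zeta\rangle\geq-2h^{1/3}-Ch^{\beta/3}\geq-CL^{-16/3}.$$
At each point of $X$ we have $V_1<h$, so the Hessian of $V_1+V_2$ is at least $L^{-4}-CL^{-5}$. The Hessian of the action for $c'$ is therefore at least $\frac34L^{-4}$ on variations vanishing at the endpoints.

Assume that $W(i')=W(0)$. For $|t|\leq J$ we can write $x_{i'+t}=x_t+\xi_t$, with $|\xi_t|\leq e^{-0.9L}$. Let $H$ be the mean of the Hessians of the action at $X+\sigma\xi$, for $0\leq\sigma\leq1$. It is symmetric and block tridiagonal, with bounded blocks. By the uniform $C^{2,\theta}$ bound, it is at least $\frac12L^{-4}$ on variations vanishing at the endpoints. Both $X$ and $X+\xi$ are critical points of the action with fixed endpoints, so $(H\xi)_t=0$ for $|t|<J$.

We conclude with a weighted estimate of Agmon type. Let $f_t=e^{\kappa(J-|t|)}-1$, with $0<\kappa\leq1$. Since $\langle H\xi,f^2\xi\rangle=0$, we have
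\begin{align*}
\tfrac12L^{-4}|f\xi|^2\leq\langle H(f\xi),f\xi\rangle
&=-\sum_t(f_{t+1}-f_t)^2\langle H_{t,t+1}\xi_{t+1},\xi_t\rangle\\
&\leq C\kappa^2\big(|f\xi|^2+|\xi|^2\big).
\end{align*}
Choosing $C\kappa^2=\frac14L^{-4}$ gives $|f\xi|\leq|\xi|\leq1$. Hence $|\xi_0|\leq1/f_0\leq\exp(-L^{1.1}/C)$. By (\ref{O}), this forces $i'=0$.
\end{proof}

Call a chain \emph{admissible} if its points belong to $O$ and $\tc\leq(2+4K)\delta^2$ on each of its steps. By (\ref{jump}), the steps $(x_{i-1},x_{i'})$ and $(x_{i'},x_{i+1})$ are admissible whenever $i'\in\Gamma(i)$.

\begin{lm}\label{chains}
Two admissible chains with the same length $T\leq L^6$ and the same endpoints have the same sequence of labels.
\end{lm}

\begin{proof}
Let $(y_t)$ and $(z_t)$ be these chains. Closing both by the same arc of $O$, we obtain two cycles of the same length, at most $T+n$, with mean excess at most $C\delta^2$. Assume that some $y_t$ is at distance greater than $\rho$ from all the points $z_{t'}$. The sums along the two cycles of the function $\psi$ attached to $y_t$ and $\rho$ then differ by at least $1$. So (\ref{stat}) gives $\rho^{2+\theta}(T+n)^{-2}\leq C\delta^2$, which is false. Hence there is a map $\pi$ from $\{0,\dots,T\}$ to itself such that $\d(y_t,z_{\pi(t)})\leq\rho$.

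Assume that $t<t'$ and $\pi(t)\geq\pi(t')$, and consider the cycle
$$(y_t,\dots,y_{t'-1},z_{\pi(t')},\dots,z_{\pi(t)-1}),$$
whose second part is empty if $\pi(t)=\pi(t')$. All its steps are admissible, except at most two. Each of these is obtained from an admissible step by moving its final point by at most $2\rho$. Appending the successor in $O$ of that final point and applying Lemma \ref{move}, we see that $\tc\leq C\rho^2$ on these two steps. The cycle therefore has length at most $2L^6$ and excess at most $C(T\delta^2+\rho^2)\leq e^{-L}$. This contradicts (\ref{long}).

So $\pi$ is strictly increasing, hence it is the identity. Thus $\d(y_t,z_t)\leq\rho$ for all $t$.
\end{proof}

We can now finish the proof of Theorem \ref{main}. Let $I$ be uniformly distributed in $\Z/n\Z$, and let $\mathcal H$ denote Shannon entropy. At most $n/8$ indices are alone in their cell. By Lemma \ref{separate}, it follows that
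\begin{equation}\label{entropy}
\mathcal H\big(W(I)\mid\Gamma(I)\big)=\frac1n\sum_i\log\frac{|\Gamma(i)|}{|\{i'\in\Gamma(i):W(i')=W(i)\}|}\geq\frac58\log2.
\end{equation}

Consider the Markov chain in which $I_0=I$ and $I_{k+1}$ is uniformly distributed in $\Gamma(I_k+J+1)$. Each $I_k$ is uniform in $\Z/n\Z$. Let $N=\lceil L^2\rceil$. Concatenating the arcs $(x_{I_k},\dots,x_{I_k+J})$ for $0\leq k<N$, and ending at $x_{I_N}$, we obtain an admissible chain of length $N(J+1)\leq L^6$. By Lemma \ref{chains}, the words $W^+(I_k)$, $k<N$, are functions of $(I_0,I_N)$. Therefore
\begin{align*}
2\log n&\geq\mathcal H\big(W^+(I_0),\dots,W^+(I_{N-1})\big)\\
&\geq\sum_{k<N}\mathcal H\big(W^+(I_k)\mid\Gamma(I_k),I_0,\dots,I_{k-1}\big)=N\,\mathcal H\big(W^+(I)\mid\Gamma(I)\big).
\end{align*}
Running along $O$ backwards gives the same bound for $W^-$. Hence
$$\mathcal H\big(W(I)\mid\Gamma(I)\big)\leq\frac{4\log n}N\leq\frac1L,$$
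which contradicts (\ref{entropy}) for large $L$. So (\ref{absurd}) is false, and Theorem \ref{main} is proved.\qed

\appendix

\section{The condition on the diagonal}

Let $M=\R/10\Z$. Set $q(s)=-s^2$ for $s\geq0$ and $q(s)=16s^2$ for $s\leq0$, and
$$c_0(x,y)=q(y-x)+\tfrac14(x^2+y^2).$$
Let $c$ be a $C^{1,1}$ cost with $c=c_0$ near $(0,0)$, $c\geq c_0$ on $[-1,1]^2$, and $c\geq10$ outside this square. We show that $c_V$ has no $C^2$ critical subsolution when $V$ is $C^2$--small.

On $[-1,1]$, the function $x^2/2+V(x)$ has second derivative between $1/2$ and $2$. It reaches its minimum $b$ at a point close to $0$, which we take as the new origin. Then
$$q(y-x)+\tfrac18(x^2+y^2)\leq c_V(x,y)-b\leq q(y-x)+\tfrac12(x^2+y^2),$$
where the first inequality holds on the square and the second near the origin. The function $v(x)=-2x|x|$ satisfies $v(y)-v(x)\leq-(y-x)^2$ for $y\geq x$. For $y\leq x$ it satisfies
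$$v(y)-v(x)\leq2(x-y)(|x|+|y|)\leq16(x-y)^2+\tfrac18(x^2+y^2).$$
Extended to $M$ with $|v|\leq3$, it is a subsolution of $c_V-b$. Since $c_V(0,0)=b$, we get $a(c_V)=b$.

Let $u$ be a critical subsolution with $u(0)=0$. For small $s>0$, the pairs $(0,s)$, $(s,0)$ and $(-s,0)$ give
$$-17s^2\leq u(s)\leq-\tfrac12s^2,\qquad u(-s)\geq\tfrac12s^2.$$
So $u$ is not twice differentiable at $0$.

\begin{thebibliography}{HLMXZ19}

\bibitem[Ber07a]{Be1}
P.~Bernard. Existence of $C^{1,1}$ critical sub-solutions of the Hamilton--Jacobi equation on compact manifolds. {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 40:445--452, 2007.

\bibitem[Ber07b]{Be2}
P.~Bernard. Smooth critical sub-solutions of the Hamilton--Jacobi equation. {\em Math. Res. Lett.}, 14:503--511, 2007.

\bibitem[BZ13]{BZ}
P.~Bernard and M.~Zavidovique. Regularization of subsolutions in discrete weak KAM theory. {\em Canad. J. Math.}, 65:740--756, 2013.

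\bibitem[BQ07]{BQ}
X.~Bressaud and A.~Quas. Rate of approximation of minimizing measures. {\em Nonlinearity}, 20:845--853, 2007.

\bibitem[Con16]{Co1}
G.~Contreras. Ground states are generically a periodic orbit. {\em Invent. Math.}, 205:383--412, 2016.

\bibitem[Con24]{Co2}
G.~Contreras. Proof of the $C^2$ Ma\~n\'e's conjecture on surfaces. arXiv:2408.01009, 2024.

\bibitem[CIL92]{CIL}
M.~G. Crandall, H.~Ishii and P.-L. Lions. User's guide to viscosity solutions of second order partial differential equations. {\em Bull. Amer. Math. Soc.}, 27:1--67, 1992.

\bibitem[DST26a]{DST1}
J.~Du, X.~Su and P.~Thieullen. $C^2$-generic Aubry sets for twist maps. arXiv:2612.20138, 2026.

\bibitem[DST26b]{DST2}
J.~Du, X.~Su and P.~Thieullen. $C^2$-generic periodicity and hyperbolicity of Aubry sets. arXiv:2612.20702, 2026.

\bibitem[FS04]{FS}
A.~Fathi and A.~Siconolfi. Existence of $C^1$ critical subsolutions of the Hamilton--Jacobi equation. {\em Invent. Math.}, 155:363--388, 2004.

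\bibitem[FR15]{FR}
A.~Figalli and L.~Rifford. Closing Aubry sets I and II. {\em Comm. Pure Appl. Math.}, 68, 2015.

\bibitem[HLMXZ19]{HLMXZ}
W.~Huang, Z.~Lian, X.~Ma, L.~Xu and Y.~Zhang. Ergodic optimization theory for a class of typical maps. Preprint, 2019.

\bibitem[Zav10]{Za2}
M.~Zavidovique. Existence of $C^{1,1}$ critical subsolutions in discrete weak KAM theory. {\em J. Mod. Dyn.}, 4:693--714, 2010.

\bibitem[Zav23]{Za3}
M.~Zavidovique. Discrete and continuous weak KAM theory: an introduction through examples and its applications to twist maps. arXiv:2308.06356, 2023.

\end{thebibliography}

\end{document}
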